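# Two dimensions per logarithm: the exponent of orthogonal range reporting

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $d\ge4$ and $\varepsilon>0$, we give a pointer-machine data structure of size $n\log^{O(1)}n$ that reports the $k$ points in a query box in $\mathbb R^d$ in time $O(\log^{\lfloor d/2\rfloor-1+\varepsilon}n+k)$. The best previous exponent was $d-3$, even on the word RAM. The new exponent matches the lower bound of Afshani, Arge and Larsen. The same method determines the exponent of the space needed for dominance reporting, computes the maxima of $n$ points in time $O(n\log^{\lfloor d/2\rfloor-1+\varepsilon}n)$, and determines the logarithmic exponent in Zarankiewicz's problem for graphs of Ferrers dimension $d$.

## 1. Introduction

Throughout, $d$ is fixed and
$$\gamma=\lfloor d/2\rfloor-1 .$$
For vectors, $p\le b$ and $p<b$ mean that the inequality holds in every coordinate. If $p<b$, we say that $p$ is *below* $b$.

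In *orthogonal range reporting*, we store $n$ points of $\mathbb R^d$ so that the $k$ points in an axis-parallel query box can be listed quickly. In *dominance reporting*, the query asks for the points below a given $b$.

We work on a pointer machine. Each record holds $O(1)$ numbers and pointers, and memory is reached only by following pointers. Coordinates can be compared. Integers of $O(\log n)$ bits can also be added and shifted, but they are never used as addresses.

### Previous results

**Query time.** Afshani, Arge and Larsen [3] proved that a pointer-machine structure of size $S$ with query time $Q+O(k)$ satisfies
$$Q=\Omega\big((\log n/\log(S/n))^{\gamma}\big).\tag{1}$$
They sharpened this slightly in [4].

Following [1–4], the best upper bound for $d\ge4$ is due to Nekrich and Rahul [17]: query time $O(\log^{d-3}n\log\log n+k)$ with $O(n\log^d n)$ space. Known word-RAM structures of near-linear size save only powers of $\log\log n$ in the query time [8, 15, 16]. Thus, for every $d\ge5$, the optimal exponent was known only to lie between $\gamma$ and $d-3$.

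**Space.** Chazelle [11] proved that box reporting in $\mathbb R^q$ with query time $O(\log^{O(1)}n+k)$ needs $\Omega(n(\log n/\log\log n)^{q-1})$ space on a pointer machine. A point $x$ lies in the open box with corners $l<u$ exactly when
$$(x,-x)<(u,-l).\tag{2}$$
Hence dominance reporting in $\mathbb R^d$ with such a query time needs
$$\Omega\big(n(\log n/\log\log n)^{\gamma}\big)\tag{3}$$
space. The known upper bounds have exponent $d-3$ on a pointer machine [1, 2] and $d-4+\varepsilon$ on the RAM [15].

**Maxima.** Kung, Luccio and Preparata [14] found the maximal elements of $n$ points in time $O(n\log^{d-2}n)$. For $d\ge4$, Gabow, Bentley and Tarjan [12] improved this to $O(n\log^{d-3}n\log\log n)$. The best previous bound is $O(n\log^{d-3}n)$, due to Chan, Larsen and Pătraşcu [8] and derandomized in [5].

**Zarankiewicz's problem.** A bipartite graph has *Ferrers dimension* at most $d$ if its sides $A,B$ can be placed in $\mathbb R^d$ so that $p\in A$ and $b\in B$ are adjacent exactly when $p<b$. For $K_{t,t}$-free graphs of this kind, the method of Tomon and Zakharov [18] gives $O(tn\log^{d-1}n)$ edges. Chalermsook, Orgo and Zarsav [6] improved this to $O(tn\log^{d-3}n)$ for $d\ge3$.

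### New results

Fix $d\ge4$ and $\varepsilon>0$. Implied constants depend only on $d$ and $\varepsilon$.

**Theorem 1.** On a pointer machine, dominance reporting in $\mathbb R^d$ can be solved with $O(n\log^{\gamma+\varepsilon}n)$ space and worst-case query time $O(\log^{\gamma+\varepsilon}n+k)$. Orthogonal range reporting can be solved with the same query time and $O(n\log^{d+\gamma+\varepsilon}n)$ space.

By (1), the optimal query exponent with $n\log^{O(1)}n$ space is therefore exactly $\gamma$. The same holds for dominance reporting, because boxes reduce to dominance (Section 4). By (3), the dominance structure attains the optimal exponents of space and query time simultaneously.

**Theorem 2.** The maxima of $n$ points in $\mathbb R^d$ can be computed deterministically in time $O(n\log^{\gamma+\varepsilon}n)$ on a word RAM that can compare input coordinates. In the same time one can decide, for each of $n$ given queries, whether some input point is below it.

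**Theorem 3.** For $t\ge2$, every $K_{t,t}$-free bipartite graph with $n$ vertices and Ferrers dimension at most $d$ has $O(tn\log^{\gamma+\varepsilon}n)$ edges. The exponent $\gamma$ cannot be lowered.

All three theorems improve the previous exponent for every $d\ge5$. For example, in dimension five the query time drops from $\log^{2+o(1)}n$ to $\log^{1+\varepsilon}n$. We do not determine the lower-order factors or optimize preprocessing time, and we claim no optimality on the RAM.

### The idea

A related idea appears in the work of Chaplick, Felsner, Hoffmann and Wiechert [9]. They express intersections of axis-parallel segments as dominance in four linear orders, obtained by projecting in opposite directions as in (2). They observe that if the segments are anchored on a common line of positive slope, then two of the four orders coincide.

Here a similar role is played by a monotone surface separating the points from the queries. In each of our problems such a surface can be arranged at little cost. Two orders need no longer coincide globally. However, the surface lets us split the problem into about $\log n$ parts, in each of which *two* of the $d$ inequalities hold automatically. A range tree removes only one inequality for the same price.

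## 2. The decomposition

### 2.1 Types

Let $X\subset\mathbb Z^e$ be finite. Let $u_\ell$ be the vector whose first $\ell$ entries are $1$ and whose other entries are $0$. The *type* $\tau(y)$ of $y\in\mathbb Z^e$ is the largest $\ell\in\{0,\dots,e\}$ such that some $x\in X$ satisfies $x\ge y+u_\ell$. If there is no such $\ell$, put $\tau(y)=-1$.

**Lemma 4.**

(a) If $x\le y$, then $\tau(x)\ge\tau(y)$. Every element of $X$ has nonnegative type.

(b) If $x\in X$, $x\le y$ and $\tau(x)=\tau(y)=\ell<e$, then $x_{\ell+1}=y_{\ell+1}$.

*Proof.* Part (a) is immediate. For (b), choose $z\in X$ with $z\ge y+u_\ell$. If $x_{\ell+1}<y_{\ell+1}$, then $z\ge x+u_{\ell+1}$, contradicting $\tau(x)=\ell$. ∎

Computing a type takes at most $e+1$ *tests* of the form "is there $x\in X$ with $x\ge y+u_\ell$?"

### 2.2 Statement

Let $m\ge2$. In this section, points and queries lie in $\{0,\dots,2^m-1\}^d$, and repetitions are allowed. Bits are read from the most significant one. A query $b$ is *admissible* for $P$ if no $p\in P$ satisfies $p\ge b$.

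Fix a large integer constant $r$, and put
$$\Lambda=d(d+1)2^d,\qquad \delta=\frac{\log\Lambda}{\log r},\qquad m_j=\lceil m/r^j\rceil,\qquad h=\lceil\log_r m\rceil .$$
Then $m_h=1$ and $(\Lambda r)^h\le(rm)^{1+\delta}=O(m^{1+\delta})$. We can make $\delta$ arbitrarily small by increasing $r$.

**Proposition 5.** Let $d\ge2$. For every finite $P$ there is a rooted tree with the following structure. Each node $\nu$ has a set $P_\nu\subseteq P$, contained in the set of its parent. Each query $b$ *visits* a subtree containing the root, and has a vector $b^\nu\le b$ at each visited node. Call
$$A_\nu(b)=\{p\in P_\nu:p<b^\nu\}$$
the *piece* of $b$ at $\nu$. The depth is at most $h$, and the nodes of depth $h$ are called *leaves*. Moreover:

1. At depth $j$, each point belongs to, and each query visits, at most $r(\Lambda r)^j$ nodes. This is $O(m^{1+\delta})$ nodes in total.
2. Each leaf $\nu$ has two designated *free* coordinates $i$, in which $p_i<b^\nu_i$ for all $p\in P_\nu$ and all queries $b$ visiting $\nu$.
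3. If $b$ is admissible, its pieces at the visited leaves partition $\{p\in P:p<b\}$.
4. A query visiting a node $\nu$ of depth $j$ has a *key* there, consisting of at most $dm_j$ bits. The key determines the $O(1)$ children it visits and its keys at those children.

### 2.3 Construction and proof

Each node $\nu$ has a set of *active* coordinates. It also has a *window* in every coordinate, which is a nonempty interval of bit positions. A child inherits every window that we do not explicitly change.

The vector $b^\nu$ is obtained from $b$ by setting all bits after the windows to zero. The key consists of the bits of $b$ in the active windows.

At the root, $P_\nu=P$, all coordinates are active, and the windows contain all $m$ bits. For every node $\nu$ of depth $j$ and every query $b$ visiting it, we maintain three invariants.

- **(I1)** Each active window has length at most $m_j$. In each active coordinate, $b$ and all points of $P_\nu$ agree on the bits before the window.
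- **(I2)** The node is of one of two kinds. A *surface node* has at least two active coordinates. A *line node* has one active coordinate and a designated inactive coordinate $f$ with $p_f<b^\nu_f$ for all $p\in P_\nu$.
- **(I3)** At a surface node other than the root, no point of $P_\nu$ has window values at least those of $b$ in all active coordinates.

At the root, the condition in (I3) is exactly admissibility.

At a node of depth $j<h$, cut each active window into at most $r$ nonempty *digits* of length at most $m_{j+1}$. Children are created by the following two rules. Empty sets are never stored.

**Line rule.** This rule applies to a set $Q$ and a coordinate $i$. For each digit of coordinate $i$ and each value of the bits preceding that digit, create a line node holding the points of $Q$ with those preceding bits. Its active coordinate is $i$, and its window there is that digit. A query visits the children whose preceding bits agree with its own.

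Each point or query goes to at most $r$ of these children. The points whose window value is smaller than the query's are partitioned among the children's pieces according to the first digit in which they differ from it.

At a line node, apply this rule to $P_\nu$ and its active coordinate, keeping the same $f$. The invariants are preserved, and the piece of the node is partitioned into the pieces of its visited children.

**Surface rule.** Number the active coordinates $T=\{1,\dots,e\}$. We process the node through an auxiliary tree of *states*. A state consists of a set $R\subseteq P_\nu$ and a current digit in each active coordinate. In these coordinates, the points of $R$ and the queries reaching the state agree on all bits before the current digits. The initial state consists of $P_\nu$ and the first digits.

In a state, the *cell* $x(p)\in\mathbb Z^e$ of a point is the vector of its current digits. Define types with respect to $X=\{x(p):p\in R\}$, and form two families of sets.

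- For $-1\le\ell<e$, $\emptyset\ne S\subseteq T$ and $z\in\mathbb Z^{T\setminus S}$, let
$$Q(\ell,S,z)=\{p\in R:\tau(x(p))>\ell,\ x(p)|_{T\setminus S}=z\}.$$
- For $0\le\ell<e$ and a digit value $v$, let
$$R(\ell,v)=\{p\in R:\tau(x(p))=\ell,\ x(p)_{\ell+1}=v\}.$$

The set $R(\ell,v)$ forms a successor state, in which coordinate $\ell+1$ advances to its next digit. If there is no next digit, this state is not created.

A query with cell $y$ computes $\ell=\tau(y)$. If $\ell=e$, it stops. Otherwise it *uses* the set $Q(\ell,S,y|_{T\setminus S})$ for every nonempty $S$, and moves to $R(\ell,y_{\ell+1})$ if that state exists.

The essential observation is:

> $(*)$ If a query with cell $y$ uses $Q=Q(\ell,S,z)$, then no $p\in Q$ satisfies $x(p)|_S\ge y|_S$.

Indeed, $x(p)$ and $y$ agree outside $S$. So the inequality would give $x(p)\ge y$, and hence $\tau(x(p))\le\tau(y)=\ell$, contrary to the definition of $Q$.

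For each set $Q=Q(\ell,S,z)$, shrink the windows of the coordinates in $S$ to their current digits, and leave the other windows as in $\nu$. Then create children of $\nu$, visited only by queries that use $Q$, as follows.

- If $|S|\ge2$, make $Q$ a surface node with active set $S$, visited by all queries that use $Q$. It satisfies (I3) by $(*)$.
- If $S=\{f\}$, then $(*)$ gives $x(p)_f<y_f$ for every $p\in Q$. Apply the line rule to $Q$ and a fixed coordinate of $T\setminus\{f\}$, with $f$ as the designated coordinate.

In both cases (I1) and (I2) hold.

**The surface rule partitions the piece.** Suppose that a query reaches a state and has type $\ell<e$. Let $p\in R$ satisfy $p<b^\nu$. Then $x(p)\le y$, so $\tau(x(p))\ge\ell$.

- If $\tau(x(p))=\ell$, Lemma 4(b) gives $p\in R(\ell,y_{\ell+1})$. Coordinate $\ell+1$ has a next digit, because the window value of $p$ there is strictly smaller than that of $b$.
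- If $\tau(x(p))>\ell$, then $x(p)\ne y$. So $S=\{i:x(p)_i<y_i\}$ is nonempty, and $p$ belongs to exactly one piece arising from $Q(\ell,S,y|_{T\setminus S})$.

Conversely, a point in a piece arising from $S$ is below $b^\nu$, has type greater than $\ell$, and has a cell that differs from $y$ exactly on $S$. This proves:

> $(**)$ If $\ell<e$, the points of $R$ below $b^\nu$ are partitioned into the pieces of the children visited from this state and the points of the next state below $b^\nu$.

The case $\ell=e$ would give a point whose current digits all exceed those of $b$. This is excluded by (I3), and at the root by admissibility. Applying $(**)$ along the query's sequence of states, and then inducting down the tree, proves property 3.

**Leaves.** At depth $h$, each active window is a single bit. Retain only the points whose active bits are all $0$, and let a query visit the leaf only if its active bits are all $1$. This changes no nonempty piece. Now every active coordinate satisfies the condition in property 2, and so does the designated coordinate of a line node. By (I2), we can choose two free coordinates.

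**Counting.** At a surface node, a point or query passes through at most $dr$ states. In each state it belongs to, or uses, at most $(d+1)2^d$ sets $Q$. This gives at most $\Lambda r$ sets. Each of them leads it to at most one surface child or at most $r$ line children.

Give surface nodes weight $r$ and line nodes weight $1$. The total weight of the nodes reached by a given point or query grows by a factor of at most $\Lambda r$ per level. This proves property 1, and shows that it reaches at most $(\Lambda r)^j$ surface nodes at depth $j$.

Finally, both rules inspect only active windows, and the active windows of a child lie inside those of its parent. This proves property 4. ∎

We record the cost of the tests, which follows from the same count.

> **(T)** For $1\le j\le h$, the cells in states at depth $j-1$ have at most $m_j$ bits per coordinate. Each point or query passes through at most $dr(\Lambda r)^{j-1}$ such states. In particular, a query makes at most $(\Lambda r)^j$ tests there, and the sets $X$ there have total size at most $|P|(\Lambda r)^j$.

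## 3. Searching the leaves

A *witness query* returns one point below $b$, or says that there is none. For integer data, negating coordinates also lets it search for a point $p\ge b$.

Each data structure on $n$ points begins by passing to *rank space*. In every coordinate, give the points distinct ranks $0,\dots,n-1$, breaking ties arbitrarily. Replace each query coordinate by the number of points with a smaller coordinate. This preserves the relation $p<b$, and costs linear space and $O(\log n)$ query time. We then take $m=\lceil\log_2(n+1)\rceil$.

We will prove the following statement for all $d\ge4$.

> **D($d$).** For every $\varepsilon>0$, there is a structure of size $O(nm^{\gamma+\varepsilon})$ that answers witness queries in time $O(m^{\gamma+\varepsilon})$ and dominance reporting queries in time $O(m^{\gamma+\varepsilon}+k)$.

**Lemma 6.** Suppose that $d=5$, or that $d\ge6$ and D($d-2$) holds. Let $0<\varepsilon\le1$, $\delta\le\varepsilon/2$ and $\beta=\gamma+\varepsilon$. Let $P$ be a subset of a rank-space set of fewer than $2^m$ points. With $O(|P|m^\beta)$ additional space, and given the subtree visited by $b$, we can do the following.

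(i) In time $O(m^\beta)$, return a point of $P$ below $b$, or conclude that all leaf pieces are empty.

(ii) If $b$ is admissible, report the $k$ points of $P$ below it in time $O(m^\beta+k)$.

*Proof for $d\ge6$.* At each leaf, store the structure D($d-2$), with parameter $\varepsilon/2$, on the coordinates that are not free. Query it with $b^\nu$. By Proposition 5, the space per point and the time apart from output are $O(m^{1+\delta}\,m^{\gamma-1+\varepsilon/2})=O(m^\beta)$. ∎

For $d=5$ the leaves are three-dimensional, and we cannot afford a search of cost $O(m)$ at each of them. We adapt the nested shallow cuttings of Nekrich [16] and Nekrich and Rahul [17].

We use two known facts about a set $V$ in three-dimensional rank space; see [1] and [17, Section 2].

- **(F1)** A pointer-machine structure of size $O(|V|)$ answers witness queries in time $O(\log(|V|+2))$ and dominance reporting queries in time $O(\log(|V|+2)+k)$.
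- **(F2)** There is an absolute constant $\alpha\ge1$ such that, for every $\kappa\ge1$, the set $V$ has a *$\kappa$-cutting*. This is a set of $O(1+|V|/\kappa)$ *apexes*, each with at most $\alpha\kappa$ points of $V$ below it. Every query $b$ with at most $\kappa$ points below it satisfies $b\le c$ for some apex $c$.

When $|V|\le\kappa$, we always use the single apex $(\infty,\infty,\infty)$.

There are at most $(|V|+1)^3$ sets of the form $\{p\in V:p<b\}$. By random sampling and a union bound, some $H\subseteq V$ of size $O(1+m|V|/\kappa)$ meets all those with more than $\kappa$ elements.

A *$\kappa$-locator* for $V$ consists of witness structures on $H$ and on the apexes of a $\kappa$-cutting. Its size is $O(1+m|V|/\kappa)$. In time $O(\log(|V|+2))$ it either returns an apex $c\ge b$ or *fails*. If it fails, then more than $\kappa$ points of $V$ are below $b$, and it returns one of them from $H$.

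*Proof of Lemma 6 for $d=5$.* Treat each of the ten triples $W$ of coordinates separately, considering only the leaves whose non-free coordinates are $W$. All cuttings and locators below use the coordinates $W$.

For a node $\nu$ and key $y$, let $U(\nu,y)\subseteq P_\nu$ be the union of the sets of those leaves in the subtree of $\nu$ that are visited with this key. This is well defined by property 4. It has two useful properties.

- If $b$ visits $\nu$ with key $y$, every point of $U(\nu,y)$ that is below $b$ in $W$ is below $b$ in all five coordinates. This follows from property 2.
- If $y$ leads to a child $\nu'$ with key $y'$, then $U(\nu',y')\subseteq U(\nu,y)$.

Put $\kappa_j=m^3\,2^{5m_j}$. A node $\nu$ of depth $j<h$ is *heavy* if $|P_\nu|>\kappa_j$, and *light* otherwise. The root is light.

**Structure.** For every heavy node or leaf $\nu$, of depth $j$, and every key $y$, store an $(\alpha\kappa_{j-1})$-cutting of $U(\nu,y)$. Call its apexes *outer*. For an outer apex $c$, let $V_c$ be the set of points of $U(\nu,y)$ below $c$. Then
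$$|V_c|=O(\kappa_{j-1}),\qquad \sum_c|V_c|=O(|P_\nu|).$$

A leaf has only one key. There we store (F1) on every $V_c$ and on $P_\nu$, using $O(|P_\nu|)$ space.

At a heavy node, store a $\kappa_j$-locator for each $V_c$, but not $V_c$ itself. Let $c'$ be an apex of this locator. The coordinatewise minimum $c\wedge c'$ has at most $\alpha\kappa_j$ points of $U(\nu,y)$ below it. Hence, for every heavy child or leaf child $\nu'$ reached from the key $y$, some outer apex of $U(\nu',y')$ is at least $c\wedge c'$. Store with $c'$ a pointer to one such apex for each of these $O(1)$ children.

Since $|P_\nu|>\kappa_j$, a heavy node uses $O(m|P_\nu|/\kappa_j)$ space per key. It has at most $2^{5m_j}$ keys, so it uses $O(|P_\nu|)$ space. The total space is therefore $O(|P|m^{1+\delta})$.

**Query.** Process the visited subtree from the top down, finding an outer apex $c\ge b$ at each heavy node and each leaf. At depth $j$ there are two cases.

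- If the parent is light, then $|U(\nu,y)|\le\kappa_{j-1}$. The only outer apex is infinite, and we find its record by searching for $y$ in a balanced tree.
- If the parent is heavy, we query the locator of the parent's outer apex. Unless it fails, it returns an apex $c'\ge b$, and we follow the pointer stored with $c'$.

At a leaf, we have $b^\nu\le b\le c$ in the coordinates $W$. So a query with $b^\nu$ on $V_c$ reports the piece, or finds a witness in it.

Apart from output, a node at depth $j$ costs $O(\log\kappa_{j-1})=O(m_{j-1}+\log m)$. The total is
$$\sum_{j=1}^h r(\Lambda r)^j\,O(m_{j-1}+\log m)=O(m^{1+\delta}\log m)=O(m^\beta).$$

If a locator fails, it supplies the witness required in (i). It also shows that $k>m^3$. For (ii), we then query the structures on the sets $P_\nu$ at all visited leaves belonging to $W$. This takes $O(m^{2+\delta}+k)=O(k)$ time. We run all locators before reporting anything, so no point is reported twice. ∎

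## 4. Proof of Theorem 1

We show that the conclusion of Lemma 6 in dimension $d\ge5$ implies D($d$). This gives D(5), then D(4) by adding a dummy coordinate, and then all the remaining cases by induction.

Fix $0<\varepsilon\le1$ and put $\beta=\gamma+\varepsilon$. Since $\beta>1$, we can choose $r>4d$ so large that $\delta\le\varepsilon/2$ and
$$(4d)^\beta\sum_{j\ge1}(\Lambda r^{1-\beta})^j\le\tfrac12 .\tag{4}$$

### Witness queries

Keep only the minimal points, and build their tree together with the structures of Lemma 6. For a query $b$, find the visited subtree and apply Lemma 6(i).

If $b$ is admissible for the minimal points, the answer is correct by property 3. Otherwise $b\le p$ for some minimal point $p$. Then no point is below $b$, and the procedure correctly returns none.

It remains to find the visited subtree. We store children and successor states in balanced search trees, indexed by their labels. Apart from tests, a node of depth $j$ then costs $O(m_j)$ time. This sums to $O(m^{1+\delta})$, and the space is $O(m^{1+\delta})$ per point.

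A test is itself a witness query in dimension at most $d$. For $j<h$, we answer the tests at depth $j-1$ by building the present witness structure recursively on each set $X$, adding dummy coordinates if necessary. Since $|X|\le2^{dm_j}$, the rank space of $X$ needs at most
$$dm_j+1\le 4dm/r^j<m$$
bits. For $j=h$ we have $|X|\le2^d$, and we scan $X$.

Let $w(m)$ be the worst case, over sets of fewer than $2^m$ points, of the larger of the query time and the space per point. By (T) and Lemma 6, there is a constant $C\ge w(1)$ such that
$$w(m)\le Cm^\beta+\sum_{j=1}^{h-1}(\Lambda r)^j\,w\big(\lfloor4dm/r^j\rfloor\big).\tag{5}$$
If $w(x)\le2Cx^\beta$ for all $x<m$, then the sum is at most $Cm^\beta$ by (4). Hence $w(m)\le2Cm^\beta$ by induction.

The same estimate applies to the tree of any subset $P$, whether or not it consists of minimal points. With $O(|P|m^\beta)$ space, we can find the subtree visited by a query in time $O(m^\beta)$.

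### Reporting queries

We make queries admissible by enlarging them, and charge the extra points to the output, as in filtering search [10].

Let $D(p)$ be the number of input points $q$ with $q\le p$. Partition the input into the layers
$$L_i=\{p:2^i\le D(p)<2^{i+1}\},\qquad i=0,1,\dots$$
For each layer, store its tree with the structures above. Also store a witness structure that searches for a maximal point of $L_i$ that is at least a given query. The total space is $O(nm^\beta)$.

Given $b$, process the layers in increasing order as follows.

1. Search for a maximal point $p$ of $L_i$ with $p\ge b$. If there is none, put $b'=b$. Otherwise put $b'=p+(1,\dots,1)$.
2. List the points of $L_i$ below $b'$ by Lemma 6(ii), and output those that are below $b$.
3. Stop if fewer than $2^{i+1}-1$ points have been output in total.

In both cases of step 1, $b'\ge b$ and $b'$ is admissible for $L_i$. In the second case, at most $D(p)<2^{i+1}$ points are below $b'$.

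To justify step 3, suppose that some answer lies in a later layer. Then there are at least $2^{i+1}$ answers. Order the answers by their first coordinate. The set of answers is closed downwards, so the $s$-th answer $p$ has $D(p)\le s$. The first $2^{i+1}-1$ answers have therefore already been output, and we do not stop.

If layer $i$ is processed, then $2^i\le k+1$. Thus $O(\log(k+2))$ layers are processed, and $O(k+1)$ points are listed. The total time is
$$O\big(m^\beta\log(k+2)+k\big)=O(m^\beta\log m+k),$$
as one sees by treating $k\le m^{2\beta}$ and $k>m^{2\beta}$ separately. Since $\varepsilon$ was arbitrary, D($d$) follows.

### Boxes

We use the standard range-tree reduction. Build a balanced binary tree on the first coordinate. At the node where the two ends of a query interval separate, the query splits into two queries, one for each child, that are one-sided in this coordinate. Repeat the construction for the other coordinates.

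Each point is stored $O(\log^d n)$ times. After $O(\log n)$ search time, a box query becomes at most $2^d$ dominance queries, suitably reflected, with disjoint outputs. This proves Theorem 1. ∎

## 5. Proof of Theorem 2

First sort the coordinates of all points and queries, and replace them by integers of $O(\log n)$ bits. We solve the *offline problem*: given points and queries with $m$-bit coordinates, decide for each query whether some point is below it.

We measure the time per point or query in units of $\log\log n$. Let $f_d(m)$ denote this cost. Grouping items by integer labels costs $O(1)$ units by deterministic integer sorting [13]. Also $f_2(m),f_3(m)=O(1)$: sort, pass to ranks, and sweep one coordinate while maintaining the staircase of the other two in a van Emde Boas tree (see [12]).

For $d\ge4$, build the tree of Section 2 and send all queries through it together. In each state, compute the types of all points and queries by $d+1$ offline instances on their cells. At each leaf, solve an offline instance in dimension $d-2$.

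The queries need not be admissible, so we make one change. **In each state of the root, first delete every point whose cell is strictly above another cell of that state.** This takes one more offline instance on the cells. Types are computed after the deletion.

Every deleted point has a surviving point of the same state below it. The deletion therefore does not change whether the state contains a point below a query.

After the deletion, suppose that a query cell $y$ has type $d$. Then $y<x$ for some surviving cell $x$. A point of the state below the query would have a cell $x'\le y<x$, which is impossible. So the query may stop. For every smaller type, $(**)$ applies. Below the root, (I3) holds automatically. Hence a query has a point below it exactly when one of its leaf pieces is nonempty.

The auxiliary instances at depth $j-1$ need at most $m_j+1$ bits per coordinate. For $j=h$ there are at most $2^d$ distinct cells, and we solve them directly in linear time. An item occurs at most twice in each of the at most $d+2$ instances of a state. By (T), it occurs at depth $j-1$ at most
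$$2(d+2)\,dr(\Lambda r)^{j-1}\le(\Lambda r)^j$$
times. Therefore
$$f_d(m)\le O(m^{1+\delta})\big(1+f_{d-2}(m)\big)+\sum_{j=1}^{h-1}(\Lambda r)^j f_d(m_j+1).$$

Choose $\beta$ and $r$ as in Section 4. By induction on $d$, the first term is $O(m^\beta)$. The recurrence then has the form (5), so $f_d(m)=O(m^\beta)$. Decreasing $\varepsilon$ absorbs the factor $\log\log n$.

To compute maxima, remove duplicate points and negate all coordinates. Rank each coordinate, breaking ties by the lexicographic order of the points. For distinct points, $p\le q$ then holds exactly when the rank vector of $p$ is below that of $q$. The minimal points are found by using the points themselves as queries. ∎

## 6. Proof of Theorem 3

We use induction on $d$ in steps of two. For $d\le3$, Chalermsook, Orgo and Zarsav [6] proved that a $K_{t,t}$-free graph of Ferrers dimension at most $d$, with at most $n$ vertices on each side, has at most $9(t-1)n$ edges.

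Let $d\ge4$, and represent the sides $A,B$ with $m=O(\log n)$ bits per coordinate. Repeatedly delete vertices of degree less than $t$. This removes fewer than $tn$ edges.

Every remaining $b\in B$ is admissible for the remaining set $A$. Indeed, suppose that $p\ge b$ for some $p\in A$. Then every neighbour $p'$ of $b$ and every neighbour $b'$ of $p$ satisfy
$$p'<b\le p<b'.$$
Both neighbourhoods have at least $t$ elements, so they give a $K_{t,t}$, a contradiction.

Apply Proposition 5 to $P=A$, and let $B_\nu$ be the set of elements of $B$ that visit the leaf $\nu$. By property 3, the subgraphs induced on the sets $P_\nu\cup B_\nu$ cover all remaining edges. They are $K_{t,t}$-free, and by property 2 they have Ferrers dimension at most $d-2$. By property 1, they have $O(nm^{1+\delta})$ vertices in total.

Taking $\delta\le\varepsilon/2$, the induction hypothesis bounds the number of edges by
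$$tn+O\big(t\cdot nm^{1+\delta}\cdot m^{\gamma-1+\varepsilon/2}\big)=O(tn\log^{\gamma+\varepsilon}n).$$

For the lower bound, Chan and Har-Peled [7] observed that Chazelle's construction [11] gives $n$ points and $n$ boxes in $\mathbb R^q$ whose incidence graph is $K_{2,2}$-free and has $\Omega(n(\log n/\log\log n)^{q-1})$ edges. By (2), this graph has Ferrers dimension at most $2q$. Taking $q=\lfloor d/2\rfloor$ shows that $\gamma$ cannot be lowered. ∎

Taking both $A$ and $B$ to be copies of the ground set gives the same upper bound for $K_{t,t}$-free comparability graphs of posets of order dimension at most $d$.
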